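# The Bender–Wu singularities are square-root branch points

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1969 Bender and Wu predicted that the eigenvalues of the quartic anharmonic oscillator, continued to complex coupling, meet only in pairs, at square-root branch points indexed by two integers. We prove this. The two integers count nodes of the eigenfunction, and each pair of integers occurs exactly once up to complex conjugation. We obtain the corresponding classification for the complex cubic oscillator and for Mathieu's equation. In particular, none of these problems ever has a triple eigenvalue.

## 1. Introduction

We consider three eigenvalue problems with a complex parameter $\alpha$:

- **(Q)** $-y''+(x^4+\alpha x^2)y=\lambda y$, with $y\in L^2(\mathbb R)$.
- **(C)** $-y''+i(x^3+\alpha x)y=\lambda y$, with $y\in L^2(\mathbb R)$.
- **(M)** $-y''+2q\cos(2x)\,y=\lambda y$, with $y$ of period $2\pi$ and $\alpha=q^2\ne0$.

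Problem (Q) is the Bender–Wu oscillator $-d^2/dx^2+x^2+\beta x^4$ after scaling, with $\alpha=\beta^{-2/3}$.

In each case the eigenvalues are the zeros of a holomorphic spectral determinant $\mathcal F(\alpha,\lambda)$, recalled in §2. Their algebraic multiplicity is the order of vanishing in $\lambda$. A *multiple point* is a point where $\mathcal F=\mathcal F_\lambda=0$. It is a *square-root point* if also $\mathcal F_\alpha\neq0$ and $\mathcal F_{\lambda\lambda}\ne0$. In that case exactly two eigenvalues meet, and
$$\lambda=\lambda_0\pm c\sqrt{\alpha-\alpha_0}+O(\alpha-\alpha_0),\qquad c\neq0 .$$

### Previous results

For (Q), the picture of Bender and Wu [3] rests on WKB approximation and numerics; see also Shanley [19]. Delabaere and Pham [4] supported it by exact WKB analysis in the semiclassical regime. Loeffel and Martin [15] excluded singularities from $|\arg\alpha|<2\pi/3$, and Simon [21] proved that singularities exist. The strongest global theorem is due to Eremenko and Gabrielov [6]: the even and the odd eigenvalues each form one analytic function, whose singularities are algebraic and locally finite over the $\alpha$-plane. That theorem neither bounds the order of the branch points nor enumerates them.

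For (C), the branch points were studied numerically and semiclassically in [1, 5]. The theorem of Grecchi and Martinez [12] excludes them from $|\arg\alpha|<4\pi/5$. Eremenko and Gabrielov [7] described the components of the real spectral locus $\{\mathcal F=0\}\cap\mathbb R^2$. Giachetti and Grecchi [11, §3] obtained a real crossing of the levels $2n$ and $2n+1$, and explicitly left its uniqueness open.

For (M), the singularities are algebraic and have no finite limit point [16, §2.22]. Blanch and Clemm [2] computed the double points for orders up to 15.

To my knowledge, branch points of higher order have not been excluded in any of the three problems.

### New results

**Theorem 1.** *In (Q), (C) and (M), every multiple point is a square-root point.*

Each equation determines certain strips in the complex plane of the independent variable. *Nodes* are the zeros of the eigenfunction well inside these strips; the definition is in §2.

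**Theorem 2.** *Let $m,n$ range over the nonnegative integers.*

*(a) The multiple points of (Q) form a family $P_{mn},\overline{P_{mn}}$, all distinct. At $P_{mn}$ there are three strips, containing $n,m,n$ nodes, and the eigenfunction has parity $(-1)^m$.*

*(b) In each of (C) and (M), the multiple points form a family $P_{mn}$, all distinct, with $\overline{P_{mn}}=P_{nm}$. In (C) there are two strips at $P_{mn}$, containing $m$ and $n$ nodes.*

*(c) Each connected component of the real spectral locus of (C) contains exactly one multiple point.*

Part (c) gives the uniqueness of the real crossings. We do not determine which sheets meet at each $P_{mn}$, or whether two multiple points can have the same $\alpha$.

### Method

Our labelling by nodes resembles an idea of Grecchi and Martinez [12], which goes back to [15]. There, a Green identity with a definite sign confines the nodes of an eigenfunction. The number of nodes then becomes a label that controls level crossing.

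Their barriers are straight lines, which work in a region free of crossings. We work with curves adapted to the equation, given by Thurston's decomposition of a projective structure. The widths of the resulting strips are continuous versions of the node numbers.

A Green identity on this decomposition again has a definite sign (§3). Its proof adapts the energy argument of Scannell and Wolf [18] for closed surfaces; see also Faltings [8]. The sign turns the crossing condition, for fixed node numbers, into a fixed-point equation for a holomorphic self-map of the upper half-plane. The Schwarz lemma finishes the proof.

The cross-ratio coordinates are those of Fock and Goncharov [9]. The use of asymptotic values to parametrize spectral loci follows [6, 7].

## 2. Subdominant solutions and the tiling

Write $\mathbb H=\{\operatorname{Im}w>0\}$ and $\overline{\mathbb H}=\mathbb H\cup\mathbb R$. A dot denotes $\partial_\lambda$ with $\alpha$ and $z$ fixed. The equations have the form $y''=Q(z)y$, where $Q$ is respectively
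$$z^4+\alpha z^2-\lambda,\qquad z^3-\alpha z+\lambda\quad(z=ix),\qquad 2q\cos2z-\lambda .$$

### Subdominant solutions

We regard the Stokes sectors as the vertices of a polygon.

In (Q) and (C) the vertices are $j\in\mathbb Z/N$, with $N=6$ and $N=5$ respectively. Vertex $j$ is the sector $|\arg z-2\pi j/N|<\pi/N$.

In (M) there are vertices $B_k$ at $\operatorname{Im}z=-\infty$ and $T_k$ at $\operatorname{Im}z=+\infty$, for $k\in\mathbb Z$. The shift $z\mapsto z+\pi$ increases $k$ by one. The sides of the polygon are $B_kB_{k+1}$ and $T_{k+1}T_k$.

Each vertex $c$ has a subdominant solution $y_c$, locally holomorphic in the parameters. Put $W_{ab}=y_ay_b'-y_a'y_b$, and let $c^+$ be the vertex following $c$ counterclockwise. The classical asymptotic theory ([20, Ch. 2]; for (M), [17, Ch. 7]) gives a normalization with the following property.

**(A)** *The Wronskian $W_{cc^+}$ is nonzero and independent of $\lambda$. There are a coordinate $\omega=\omega_c(z)$ and constants $C\ne0$, $\delta>0$, all independent of $\lambda$, such that*
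$$y_{c^+}/y_c=Ce^{2\omega}\bigl(1+O(|\omega|^{-\delta})\bigr),\qquad \omega\to\infty,\quad -\tfrac\pi3\le\arg\omega\le\tfrac{4\pi}3,$$
*locally uniformly in $\lambda$. The ray $\omega>0$ runs to the vertex $c$.*

In (Q) and (C), $\omega$ consists of the positive powers in the expansion of $\int\sqrt Q\,dz$. These do not involve $\lambda$, because $\deg Q\geq3$. In (M), $\omega=\pm\sqrt{-q}\,e^{\pm iz}$, with signs depending on the vertex.

We normalize so that $y_{j+3}(z)=y_j(-z)$ in (Q). In (M) we require $y_{B_{k+1}}(z)=y_{B_k}(z-\pi)$, and likewise for $T_k$. The spectral determinants are
$$\mathcal F=W_{03}\ \text{ in (Q)},\qquad \mathcal F=W_{14}\ \text{ in (C)},\qquad \mathcal F=(\operatorname{tr}M)^2-4\ \text{ in (M)},$$
where $M$ is the monodromy over the period $\pi$.

For a counterclockwise triangle $(a,b,c)$ whose three Wronskians are nonzero, set
$$F_{abc}=\frac{W_{cb}\,y_a}{W_{ab}\,y_c}.$$
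Its asymptotic values at $a,b,c$ are $0,1,\infty$. Its asymptotic value at any vertex $d$ is $W_{cb}W_{ad}/(W_{ab}W_{cd})$, and it takes this value exactly at the zeros of $y_d$.

For the diagonal $ac$ of a counterclockwise quadrilateral $(a,b,c,d)$, set
$$X_{ac}=\frac{W_{ad}W_{bc}}{W_{ab}W_{cd}} .$$
The Plücker relation $W_{ac}W_{bd}=W_{ab}W_{cd}+W_{ad}W_{bc}$ gives
$$1+X_{ac}=\frac{W_{ac}W_{bd}}{W_{ab}W_{cd}},\qquad 1+X_{ac}^{-1}=\frac{W_{ac}W_{bd}}{W_{ad}W_{bc}}. \tag{1}$$

### The tiling

We use one substantial external result.

**Grafting theorem** (Gupta–Mj [13, Theorems 1.1 and 1.2]; in the generality stated here, Ghosh–Gupta [10, Theorem 1.1]). *Consider a compact bordered surface with at least one marked point on each boundary component, and at least three in total if the genus is zero. Grafting is a homeomorphism from the space of pairs (crowned hyperbolic structure, measured lamination) onto the space of marked meromorphic projective structures. A boundary component with $k$ marked points corresponds to a pole of order $k+2$.*

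Grafting inserts a lune of angle $\theta$ along a leaf of weight $\theta$, and a lune of infinite angle along each boundary geodesic. The cusps correspond to the Stokes sectors [13, §4.1]. The inverse construction, by maximal round discs, is canonical [14], so it respects symmetries.

For (Q) and (C) the surface is a disc with $N$ marked points. The marked structures are the equations $y''=Qy$ with $Q$ monic and centred of degree $N-2$. A lamination is a weighted set of noncrossing diagonals. We complete it to a triangulation $\mathcal T$ by adding diagonals of weight zero. The theorem then says that the $z$-plane is tiled by one tile for each triangle, diagonal and side of $\mathcal T$, as follows.

**(T1)** For each edge $e=ac$, the Wronskian $W_e=W_{ac}$ is nonzero. The function $F_{abc}$ maps the tile of the triangle $(a,b,c)$ bijectively onto the ideal triangle in $\mathbb H$ with vertices $0,1,\infty$.

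**(T2)** Put $\zeta=s+ih=\log(F_{abc}/i)$. The triangle lies in $-\pi/2<h\le0$, and its edge $e=ac$ is $h=0$. The continuation of $\zeta$ maps the tile of $e$ bijectively onto a strip $0\le h\le\theta_e$ if $e$ is a diagonal of weight $\theta_e$, and onto the half-plane $h\ge0$ if $e$ is a side.

**(T3)** If $e$ is a diagonal, the coordinate defined from the other triangle $(c,d,a)$ is $\tilde\zeta=\xi_e-\zeta$, where
$$e^{\xi_e}=X_e,\qquad \operatorname{Im}\xi_e=\theta_e\ge0.$$

**(T4)** For large $R$, the ends of the tiles at $c$ make up the *tract* of $c$. This is the component of $\{|F_{abc}|>R\}$ containing the far part of the ray $\omega_c>0$. The coordinate $\zeta$ maps it bijectively onto a right half-plane.

The numbers $\operatorname{Re}\xi_e$ are the shear coordinates of the hyperbolic polygon. Conversely, given $\mathcal T$, any numbers $\xi_e\in\overline{\mathbb H}$ determine a unique marked equation, which depends continuously on them.

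Two operations will be needed. A diagonal of weight zero may be flipped without changing the equation or the other weights. Complex conjugation of the equation reflects $\mathcal T$ and replaces $X_e$ by $1/\overline{X_e}$ and $\xi_e$ by $-\overline{\xi_e}$.

A **node** in the strip of a diagonal $e$ is a zero of the eigenfunction with $\pi/2\le h\le\theta_e-\pi/2$.

### The tiling for Mathieu's equation

Apply the grafting theorem on $\mathbb C/2\pi\mathbb Z$, which corresponds to an annulus with two marked points on each boundary component. The lamination is invariant under the shift by $\pi$. Its weighted leaves are arcs between cusps or the core geodesic, since a spiralling leaf would give infinite measure to an arc crossing the core.

If no weighted leaf crosses the core, the monodromy is hyperbolic. At an eigenvalue its trace is $\pm2$, so some leaf joins the two boundary components, and the core is not a leaf. In the universal cover, a diagonal joining two lower vertices or two upper vertices would cross its own shift, so there is none. After relabelling, the lamination is therefore carried by the triangulation
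$$\{B_kT_k,\ B_{k+1}T_k:\ k\in\mathbb Z\}, \tag{2}$$
and (T1)–(T4) hold with shift-invariant data.

Conversely, shift-invariant data on (2) give a potential $\sum_{|k|\le2}c_ke^{ikz}$ with $c_{\pm2}\neq0$. It is invariant under an automorphism of the cylinder of order two that preserves each end. This automorphism is $z\mapsto z+\pi$, so $c_{\pm1}=0$. A translation then gives (M), with $\alpha=c_2c_{-2}$ and $\lambda=-c_0$ depending continuously on the data.

## 3. The Green inequality

Fix an equation with its tiling, and write $\dot\xi_e=\dot X_e/X_e$.

**Proposition 3.** *Summing over the diagonals of $\mathcal T$ (over one period in (M)),*
$$\sum_e \operatorname{Im}\dot\xi_e\;\operatorname{Re}\frac{\dot W_e}{W_e}>0. \tag{3}$$

**Proof.** For a triangle $\Delta=(a,b,c)$, let $F=F_{abc}$ and consider the holomorphic vector field $(\dot F/F')\,\partial_z$. A cyclic permutation of $a,b,c$ changes $F$ by a Möbius map independent of $\lambda$, so the field depends only on $\Delta$. In the coordinate $\zeta$ of the edge $e=ac$ it equals $v(\zeta)\partial_\zeta$, where $v=\dot F/F$. The function $v$ is holomorphic on the tiles of $\Delta$ and $e$. Put $\eta=\operatorname{Im}v$.

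*Step 1: behaviour at infinity.* We have $\zeta=\log(y_a/y_c)+k(\lambda)$ for some function $k$. Also $y_a=(W_{ac}/W_{c^+c})\,y_{c^+}+By_c$, with $B$ independent of $z$. By (A), for $|\arg\omega_c|\le\pi/3$,
$$\zeta=2\omega_c+\log W_e+k(\lambda)+C_0+O(|\omega_c|^{-\delta}), \tag{4}$$
where $C_0$ is independent of $\lambda$.

The far part of this sector lies in the tract of $c$, and its image contains the far part of $|\arg\zeta|\le\pi/4$. By (T4), it therefore contains the ends at $c$ of the triangle and, if $e$ is a diagonal, of its strip.

Cauchy's estimate in $\lambda$ allows us to differentiate (4). The same argument applies at $a$, and we obtain
$$v=\dot k\pm\dot W_e/W_e+O(|\zeta|^{-\delta}),\qquad |\arg(\pm\zeta)|\le\pi/4. \tag{5}$$

If $e$ is a side, then $a=c^+$ and $\dot W_e=0$, and (4) holds in the whole sector in (A). The inverse of (4) agrees with the parametrization of the half-plane tile, by the identity theorem. So $v=\dot k+O(|\zeta|^{-\delta})$ for $-\pi/4\le\arg\zeta\le5\pi/4$.

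By Cauchy's estimate in $\zeta$, on the tile of $e$ and in the two adjacent cusps of $\Delta$ we have
$$v=O(1),\qquad v'=O(|\zeta|^{-1-\delta}),\qquad v''=O(|\zeta|^{-2-\delta}). \tag{6}$$

*Step 2: triangles.* Let $H$ be half the divergence of the vector field, viewed as a real field, in the hyperbolic metric of $\Delta$. This metric is $|d\zeta|/\cos h$, so
$$H=\eta_h+\eta\tan h .$$
Since $\eta$ is harmonic, $H_{ss}+H_{hh}=2H/\cos^2h$. The flux of $H\nabla H$ out of $\Delta$ through $e$ is
$$I(\Delta,e)=J(0),\qquad\text{where}\quad J(h)=\int_{\mathbb R}\eta_h(\eta_{hh}+\eta)\,ds .$$
The integral converges absolutely by (6).

Cut each cusp along a segment $|s|=R$ in the coordinate of an adjacent edge. On this segment $H$ and $\nabla H$ are bounded, and its length tends to zero as $R\to\infty$. Flux is conformally invariant, so Green's formula gives
$$\sum_{e\subset\partial\Delta}I(\Delta,e)=\iint_\Delta\bigl(|\nabla H|^2+2H^2\bigr)\,dA\ \ge0, \tag{7}$$
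with gradient and area taken in the hyperbolic metric.

*Step 3: strips and half-planes.* For each edge let
$$E_e=\iint\bigl(|\nabla\eta|^2+|\nabla\eta_h|^2\bigr)\,ds\,dh,$$
the Euclidean integral over its tile. Apply Green's formula to the harmonic functions $\eta$ and $\eta_h$. By (6), the terms on distant vertical segments and on large semicircles tend to zero. Hence
$$I(\Delta,e)=-E_e\quad\text{if $e$ is a side}, \tag{8}$$
and $J(\theta_e)-J(0)=E_e$ if $e$ is a diagonal.

For a diagonal, let $\tilde\Delta$ be the other adjacent triangle. By (T3), its quantities are $\tilde v=\dot\xi_e-v$ and $\tilde h=\theta_e-h$. Thus
$$I(\tilde\Delta,e)=-J(\theta_e)+\operatorname{Im}\dot\xi_e\int_{h=\theta_e}\eta_h\,ds .$$
Since $\eta_h=\operatorname{Re}v'$, formula (5) shows that the last integral is $2\operatorname{Re}(\dot W_e/W_e)$. Therefore
$$I(\Delta,e)+I(\tilde\Delta,e)=-E_e+2\operatorname{Im}\dot\xi_e\,\operatorname{Re}(\dot W_e/W_e). \tag{9}$$
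This includes the case $\theta_e=0$.

*Step 4: summation.* Sum (7) over the triangles and use (8) and (9). Twice the left side of (3) is then at least the sum of $E_e$ over all edges.

If $E_e=0$ for a side, then $v$ is constant, so $\dot F$ is a constant multiple of $F$. The Schwarzian derivative of $F$ then has zero $\lambda$-derivative. But this Schwarzian is $-2Q$, and $\dot Q=\pm1$. So $E_e>0$ for every side. ∎

## 4. A common normal form

In each problem we single out a *standard triangulation*, with two kinds of diagonals and two coordinates $u=(u_1,u_2)\in\overline{\mathbb H}^2$. We also specify a set of *admissible* pairs $(\mu,\nu)$.

| | first kind | second kind | admissible $(\mu,\nu)$ |
|---|---|---|---|
| (C) | $\xi_{02}=u_1$ | $\xi_{03}=u_2$ | $\mu,\nu$ odd integers |
| (Q) | $\xi_{14}=2u_1$ | $\xi_{51}=\xi_{24}=u_2$ | $\mu\in\frac12+\mathbb Z$, $\nu$ an odd integer |
| (M) | $\xi_{B_kT_k}=2u_1$ | $\xi_{B_{k+1}T_k}=2u_2$ | $\mu,\nu\in\frac12+\mathbb Z$ |

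By §2, these data determine a point $G(u)=(\alpha,\lambda)$, continuously in $u$. In (Q) the polynomial is even, by uniqueness, because the data are centrally symmetric.

The map $G$ is injective on $\mathbb H^2$, because the tiling is canonical. In (M) this uses two observations. Replacing $q$ by $-q$ is a translation of $z$. Also, a diagonal is of the first kind exactly when the triangle on its right has two lower vertices.

For each $u\in\overline{\mathbb H}^2$, the cross-ratios are holomorphic and nonzero near $G(u)$. Their logarithms, halved where the table requires, give a holomorphic germ $U=(U_1,U_2)$ at $G(u)$ with $U\circ G=\mathrm{id}$ near $u$. On $\mathbb H^2$, invariance of domain shows that $G$ is open. There $U$ is a holomorphic local inverse of $G$, so $G$ is locally biholomorphic.

Put
$$D_{\mu\nu}(u)=1-e^{u_1-i\pi\mu}-e^{i\pi\nu-u_2}.$$

**Proposition 4.**

*(i) Every multiple point lies in $G(\overline{\mathbb H}^2)$.*

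*(ii) We have $\dot U_1\neq0$, and $\tau(u)=\dot U_2/\dot U_1$ defines a continuous map $\overline{\mathbb H}^2\to\mathbb H$, holomorphic on $\mathbb H^2$.*

*(iii) $\mathcal F(G(u))=0$ if and only if $D_{\mu\nu}(u)=0$ for some admissible pair. In that case $\mathcal F$ equals $D_{\mu\nu}\circ U$ times a nonvanishing holomorphic factor near $G(u)$.*

**Proof.** We check below that, for each standard triangulation,
$$\dot W_e/W_e=-\dot U_2\ \text{ (first kind)},\qquad \dot W_e/W_e=\dot U_1\ \text{ (second kind)}. \tag{10}$$
Then (3) becomes
$$\operatorname{Im}\bigl(\overline{\dot U_1}\,\dot U_2\bigr)>0, \tag{11}$$
which proves (ii). Recall that the Wronskians of sides are independent of $\lambda$.

*Case (C).* We have
$$X_{02}=\frac{W_{03}W_{12}}{W_{01}W_{23}},\qquad X_{03}=\frac{W_{04}W_{23}}{W_{02}W_{34}},$$
which gives (10). The Plücker relations give
$$1+e^{U_1}+e^{-U_2}=\frac{W_{02}W_{03}}{W_{01}W_{23}W_{04}}\,W_{14},$$
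which proves (iii).

Every triangulation of a pentagon is a fan from one vertex. The fans from $1$ and $4$ contain the diagonal $14$, so they cannot occur at an eigenvalue, by (T1).

In the fans from $2$ and $3$, the diagonal $14$ is the flip of a diagonal $e$. By (1), $W_{14}$ is a nonvanishing multiple of $1+X_e$. Inequality (11) holds for every fan after relabelling, so $\dot X_e\ne0$ and the eigenvalue is simple. This proves (i).

*Case (Q).* We have
$$X_{14}=\frac{W_{15}W_{24}}{W_{12}W_{45}},\qquad X_{24}=X_{51}=\frac{W_{54}W_{01}}{W_{50}W_{14}},\qquad W_{24}=W_{15},$$
which gives (10). By (1),
$$(1+X_{51}^{-1})(1+X_{24}^{-1})=X_{14}\frac{W_{04}W_{13}}{W_{01}W_{34}} .$$
The Plücker relation for $(0,1,3,4)$ now yields
$$\frac{W_{14}}{W_{01}W_{34}}\,W_{03}=e^{-2U_1}\prod_\pm\bigl(1+e^{-U_2}\pm ie^{U_1}\bigr).$$
The two factors cannot vanish together. This proves (iii).

The lamination of an even equation is centrally symmetric. It extends to a symmetric triangulation containing a diameter: if no diameter is present, add one in the central cell, and then triangulate the two halves symmetrically.

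At an eigenvalue the diameter is not $03$, by (T1). If it is $14$, the triangulation is either the standard one or $\{14,13,40\}$. In the latter case $W_{03}$ is a nonvanishing multiple of $1+X_{14}$, where now
$$X_{14}=\frac{W_{10}W_{34}}{W_{13}W_{40}},\qquad W_{40}=-W_{13}.$$
If $\dot X_{14}=0$, then $\dot W_{13}=\dot W_{40}=0$, and every term of (3) vanishes. This is impossible, so the eigenvalue is simple.

Finally, conjugation exchanges the diameters $25$ and $14$. Thus **in case (Q), statement (i) is to be read up to complex conjugation**, and it is proved in that form.

*Case (M).* Put $W=W_{B_0T_0}$, $\widetilde W=W_{B_1T_0}$ and $\kappa=W_{B_0B_1}W_{T_1T_0}$. The quadrilaterals $(B_0,B_1,T_0,T_{-1})$ and $(B_1,T_1,T_0,B_0)$ give
$$e^{2U_1}=\widetilde W^2/\kappa,\qquad e^{2U_2}=\kappa/W^2,$$
and (10) follows.

We have $y_{T_1}+y_{T_{-1}}=(\operatorname{tr}M)\,y_{T_0}$. The Plücker relation gives $W_{B_0T_1}\widetilde W=\kappa+W^2$. Taking the Wronskian of the first identity with $y_{B_0}$, we find
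$$\operatorname{tr}M=\frac{\kappa+W^2+\widetilde W^2}{W\widetilde W}.$$
Hence
$$\mathcal F=e^{2U_2-2U_1}\prod_{\pm,\pm}\bigl(1\pm ie^{U_1}\pm ie^{-U_2}\bigr).$$
No two of the four factors vanish together, which proves (iii). Statement (i) was proved at the end of §2. ∎

In (C) and (M), reflection preserves the standard triangulation, up to relabelling in (M), and exchanges the two kinds of diagonals. Hence
$$\overline{G(u_1,u_2)}=G(-\bar u_2,-\bar u_1)\qquad\text{in (C) and (M)}. \tag{12}$$

We need one boundary property of $\tau$.

**Lemma 5.** *In (Q) and (M), suppose that $u_1$ is real and $|e^{-u_2}|^2=1+e^{2u_1}$. Then*
$$\operatorname{Re}\tau(u)=-\frac{e^{2u_1}}{1+e^{2u_1}} .$$

**Proof.** The diagonals of the first kind have weight zero. Flip them: $14$ becomes $25$, and $B_kT_k$ becomes $B_{k+1}T_{k-1}$. The new diagonals have cross-ratio $e^{-2U_1}$. By (1), the cross-ratios of the remaining diagonals are multiplied by $1+e^{2U_1}$ in (Q), and by its square in (M).

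Now reflect. The result is the standard triangulation for the conjugate equation, and the flipped diagonals are again of the first kind. The weights are unchanged, so its coordinates are
$$\bigl(u_1,\ -\bar u_2-\log(1+e^{2u_1})\bigr).$$
By hypothesis this equals $u$. So $G(u)$ is real, and the two labelled equations are isomorphic.

The cross-ratio identities just used hold at all nearby parameter points $p$. Hence, near $G(u)$,
$$U_1(\bar p)=\overline{U_1(p)},\qquad U_2(\bar p)=-\overline{U_2(p)+\log(1+e^{2U_1(p)})}.$$
For real $p$, it follows that $U_1$ is real and $2\operatorname{Re}U_2=-\log(1+e^{2U_1})$. Differentiate in the real $\lambda$-direction and divide by $2\dot U_1$. ∎

## 5. Proof of Theorem 1

### The fixed-point equation

Suppose that $D_{\mu\nu}(u)=0$, and define $t$ by $1+t=e^{u_2-i\pi\nu}$. Then $e^{u_1-i\pi\mu}=t/(1+t)$, and
$$\partial_\lambda(D_{\mu\nu}\circ U)=\frac{\dot U_1}{1+t}\,\bigl(\tau(u)-t\bigr). \tag{13}$$
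So $G(u)$ is a multiple point exactly when $t=\tau(u)$. This forces $t\in\mathbb H$.

For $t\in\mathbb H$, both $1+t$ and $t/(1+t)$ lie in $\mathbb H$. Changing $\mu$ and $\nu$ by even integers does not change $D_{\mu\nu}$. We may therefore write $u=u(t)$, where
$$u_1(t)=\operatorname{Log}\frac t{1+t}+i\pi\mu,\qquad u_2(t)=\operatorname{Log}(1+t)+i\pi\nu$$
with principal logarithms. In particular,
$$\pi\mu<\operatorname{Im}u_1<\pi(\mu+1),\qquad \pi\nu<\operatorname{Im}u_2<\pi(\nu+1). \tag{14}$$
Thus $u$ determines $(\mu,\nu)$. Since $u\in\overline{\mathbb H}^2$, each of $\mu,\nu$ is either positive or equal to $-\frac12$.

It remains to solve, for each such admissible pair,
$$\Phi(t)=t,\qquad\text{where }\ \Phi(t)=\tau(u(t)).$$

**Lemma 6.** *There is no multiple point with $\mu=-\frac12$ or $\nu=-\frac12$.*

**Proof.** Only (Q) and (M) are concerned. The value $\nu=-\frac12$ occurs only in (M), where (12) and (14) reduce it to $\mu=-\frac12$.

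Let $\mu=-\frac12$. The condition $\operatorname{Im}u_1\ge0$ says that $\arg\frac t{1+t}\geq\frac\pi2$. Equivalently, $t$ lies in the half-disc
$$K=\{t\in\mathbb H:\ |t+\tfrac12|\le\tfrac12\}.$$
On $K$ we have $\arg(1+t)<\pi/2$, so $\nu$ must be positive. Then $g(t)=\Phi(t)-t$ is continuous on $K$ and holomorphic in its interior.

On the semicircle, $u_1$ is real and $1+t=1/(1-ie^{u_1})$. Hence
$$|e^{-u_2}|^2=1+e^{2u_1},\qquad \operatorname{Re}t=-\frac{e^{2u_1}}{1+e^{2u_1}} .$$
By Lemma 5, $\operatorname{Re}g=0$ there. Schwarz reflection extends $g$ holomorphically to $\mathbb H$, with $g(t^*)=-\overline{g(t)}$, where $t^*$ is the inverse of $t$ in the circle.

For $t\in K$,
$$\operatorname{Im}g(t^*)=\operatorname{Im}g(t)>-\operatorname{Im}t .$$
So the harmonic function $\operatorname{Im}g$ has nonnegative lower limit at every boundary point of $\mathbb H$, including $\infty$. As $t\to-\frac12$, the point $u(t)$ converges in $\overline{\mathbb H}^2$, so $\operatorname{Im}g$ has a positive limit. By the minimum principle, $\operatorname{Im}g>0$ throughout $\mathbb H$. Thus $g$ has no zero in $K$. ∎

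**Lemma 7.** *If $\mu,\nu>0$, then $\Phi$ has exactly one fixed point $t_0\in\mathbb H$, and $|\Phi'(t_0)|<1$.*

**Proof.** Now $u(t)\in\mathbb H^2$ for all $t\in\mathbb H$, so $\Phi$ is a holomorphic self-map of $\mathbb H$. Let $d$ be the hyperbolic distance, and let $C$ denote constants independent of $t$.

The maps $t\mapsto1+t$ and $t\mapsto t/(1+t)$ are automorphisms of $\mathbb H$, and $\bigl|\log|w|\bigr|\le d(w,i)$. Hence
$$|\operatorname{Re}u_j(t)|\le C+d(t,i).$$
By (14), $\operatorname{Im}u_j(t)$ stays in a compact subset of $(0,\infty)$. The formula
$$\cosh d(w,w')=1+\frac{|w-w'|^2}{2\operatorname{Im}w\operatorname{Im}w'}$$
therefore gives $d(u_j(t),i)\le C+2\log(1+d(t,i))$. Applying the Schwarz–Pick lemma to $\tau$ in each variable, we obtain
$$d(\Phi(t),i)\le C+4\log\bigl(1+d(t,i)\bigr).$$

So $\Phi$ maps a large closed hyperbolic disc into itself, and it has a fixed point by Brouwer's theorem. The same estimate shows that $\Phi$ is not an automorphism. By the Schwarz lemma, the fixed point is unique and $|\Phi'(t_0)|<1$. ∎

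### Nondegeneracy

By Proposition 4 and Lemmas 6 and 7, the multiple points are exactly the points $G(u(t_0))$, one for each admissible pair with $\mu,\nu>0$, together with their conjugates in (Q).

Fix such a pair. Put $\mathcal D=D_{\mu\nu}\circ U$ and $(\alpha(t),\lambda(t))=G(u(t))$. Since $u(t_0)\in\mathbb H^2$, the germ $U$ is biholomorphic, so $d\mathcal D\neq0$. At the multiple point $\mathcal D_\lambda=0$, and therefore $\mathcal D_\alpha\ne0$.

Differentiating $\mathcal D(\alpha(t),\lambda(t))=0$ gives $\alpha'(t_0)=0$. Differentiating (13) along the same curve then gives
$$\mathcal D_{\lambda\lambda}\,\lambda'(t_0)=\frac{\dot U_1}{1+t_0}\bigl(\Phi'(t_0)-1\bigr)\neq0 .$$
So $\mathcal D_{\lambda\lambda}\ne0$. By Proposition 4(iii), the point is a square-root point. By symmetry, so is its conjugate. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

**Enumeration.** Let $P_{mn}$ be the multiple point with
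$$(\mu,\nu)=\begin{cases}(m+\frac12,\ 2n+1)&\text{in (Q)},\\ (2m+1,\ 2n+1)&\text{in (C)},\\ (m+\frac12,\ n+\frac12)&\text{in (M)}.\end{cases}$$
These are all the positive admissible pairs. The points are distinct, by (14) and the injectivity of $G$ on $\mathbb H^2$.

In (Q), the diameter $14$ has positive weight at every $P_{mn}$, while $25$ has positive weight at every $\overline{P_{mn}}$. These diameters cross, so the two families are disjoint. In (C) and (M), formulas (12) and (14) give $\overline{P_{mn}}=P_{nm}$.

**Nodes.** First take the strip of $ac$ next to a triangle $(a,b,c)$ for which $y_b$ is the eigenfunction. This covers the triangles $(0,1,2)$ and $(3,4,0)$ in (C), and $(5,0,1)$ and $(2,3,4)$ in (Q).

The zeros of $y_b$ are the points where $F_{abc}=1$, that is, $\zeta=i(2\pi k-\pi/2)$ with $k\in\mathbb Z$. Such a point is a node exactly when $\pi\le2\pi k\le\theta_e$. By (14), there are $m$ and $n$ nodes in the two strips of (C), and $n$ nodes in each outer strip of (Q).

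In the central strip of (Q), the eigenfunction $y_3$ vanishes where
$$F_{124}=\frac{W_{42}W_{13}}{W_{12}W_{43}}=1+X_{24}^{-1}=\frac{t_0}{1+t_0}.$$
Let $\varphi\in(0,\pi)$ be the argument of this number. The zeros have $h=\varphi-\pi/2+2\pi k$, and the strip has width $2\varphi+(2m+1)\pi$. The node condition is
$$\pi\le\varphi+2\pi k\le2\varphi+(2m+1)\pi,$$
which means $1\le k\le m$. So there are $m$ nodes.

The symmetry $z\mapsto-z$ acts on the central strip by $\zeta\mapsto\xi_{14}-\zeta$ and permutes its nodes. Its fixed point $z=0$ is the centre of the strip, whose width exceeds $\pi$. So the eigenfunction vanishes at $0$ exactly when $m$ is odd. Every eigenfunction of (Q) is even or odd, so the parity is $(-1)^m$. This proves (a) and (b).

**The real locus of (C).** At a real point, the set of diagonals of positive weight is invariant under $j\mapsto-j$. It is therefore empty, or $\{14\}$, or $\{02,03\}$. In the first two cases $14$ can be included in $\mathcal T$, so $W_{14}\ne0$.

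Every real spectral point is thus $G(u)$ with $u\in\mathbb H^2$. By (12), such a point is real exactly when $u_2=-\bar u_1$. The spectral equation then reads
$$1+2\operatorname{Re}e^{u_1}=0 .$$
Its solutions in $\mathbb H$ form one connected curve in each strip
$$2\pi n+\tfrac\pi2<\operatorname{Im}u_1<2\pi n+\tfrac{3\pi}2,\qquad n\ge0 .$$
Since $G$ is a homeomorphism of $\mathbb H^2$ onto an open set, the images of these curves are the components of the real spectral locus. By (b), the real multiple points are the points $P_{nn}$. By (14), $P_{nn}$ lies on the $n$-th curve. This proves (c). ∎
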